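\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\setlist[enumerate]{leftmargin=2.2em,itemsep=0.25em,topsep=0.4em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\KL}{\mathrm{D}_{\mathrm{KL}}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
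\newcommand{\Ot}{\widetilde O}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm{d}}

\title{Polytope Volume in Subcubic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the volume of a polytope given by $m$ linear inequalities can be
estimated within a factor $1\pm\varepsilon$ using
$\Ot(m^{(3+\omega)/2}/\varepsilon^2)$ operations on real numbers, where
$\omega$ is the exponent of matrix multiplication. This is
$\Ot(m^{2.686}/\varepsilon^2)$. When $m$ is proportional to the dimension, the
earlier running times known to us are at least quartic. We also produce a
nearly uniform point in $\Ot(m^{5/2})$ operations, which matches Vaidya's
classical bound for linear programming. Neither result assumes a rounded body
or a warm start.
The algorithm anneals along a barrier path, on which the covariance is
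controlled by the $m$ mean slacks, and these means move slowly. Each target is
sampled by a billiard in a lifted domain. A boundary estimate shows that a
typical collision involves few nearby constraints, so that many trajectories,
at different temperatures, can share one matrix product.
\end{abstract}

\section{Introduction}\label{sec:intro}

Estimating the volume of a convex body has driven the theory of
high-dimensional sampling since Dyer, Frieze, and Kannan \cite{DFK91} solved
the problem in randomized polynomial time. The fastest algorithms write the
volume as a product of ratios along a path of logconcave measures, and estimate
each ratio by sampling \cite{LV06,CV18}. For a well-rounded body in $\R^n$,
Gaussian cooling does this with $\Ot(n^3/\varepsilon^2)$ membership queries
\cite{CV18}.

Recent work asks how much the geometry can change along such a path. Gao, Ji,
and Liu \cite{GJL26} proved that a Gaussian tilt of an isotropic body can have
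a directional variance of order $n^{2/5}$, and no larger. A metric fitted to
one target can therefore be a poor fit for another. Kook and Vempala
\cite{KV26} showed that the thin-shell variance is nevertheless stable, and
sampled near-isotropic bodies from a cold start with $\Ot(n^{5/2})$ queries.

These bounds count queries, but the purpose behind them is a small running
time, above all for a polytope
\[
  \cP=\{x\in\R^n:Ax\le b\},\qquad A\in\R^{m\times n}.
\]
Suppose that $m\asymp n$. Merely writing down $n^3$ query points takes $n^4$
operations. Walks that use the constraints explicitly take fewer steps, but
they solve linear systems at each step, and the resulting volume algorithm of
Lee and Vempala \cite{LV18} costs $\Ot(m^2n^{\omega-1/3}/\varepsilon^2)$. By
contrast, a linear function can be optimized over $\cP$ in $\Ot(m^{5/2})$
operations \cite{Vai89}, and even faster \cite{CLS21}. The volume of a
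parallelepiped is a determinant, which costs $O(m^\omega)$. This gap raises
the following question:
\begin{center}
  \emph{Can the volume of a general polytope be estimated in less time than\\
  Gaussian elimination takes to compute a determinant?}
\end{center}
We show that it can.

\subsection{Main results}

The input consists of $A$, $b$, an accuracy $\varepsilon\in(0,1/2)$, and a
point $x_0$ with $B_r(x_0)\subseteq\cP\subseteq B_R(x_0)$. The notation $\Ot$
hides powers of $\log(mR/(r\varepsilon))$. We fix any $\omega\in(2,3]$ such
that $m\times m$ matrices can be multiplied in $O(m^\omega)$ operations. One
may take $\omega=2.372$ \cite{ADV25}.

\begin{theorem}\label{thm:main}
There are randomized algorithms with the following guarantees.
\begin{enumerate}
  \item[\textup{(i)}] The first returns a point whose law is within total
  variation distance $\varepsilon$ of the uniform law on $\cP$. Its expected
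  number of operations is
  \[
    \Ot\bigl(m^{5/2}+m^\omega\bigr).
  \]
  \item[\textup{(ii)}] The second returns a number that lies in
  $(1\pm\varepsilon)\vol(\cP)$ with probability at least $3/4$. Its expected
  number of operations is
  \[
    \Ot\bigl(m^{(3+\omega)/2}\,\varepsilon^{-2}\bigr).
  \]
\end{enumerate}
For $\omega=2.372$, the bounds are $\Ot(m^{2.5})$ and
$\Ot(m^{2.686}\varepsilon^{-2})$.
\end{theorem}

The matrix $A$ may be dense and may contain redundant rows, and all
preprocessing is included in the bounds. With schoolbook multiplication, part
(ii) still gives a cubic algorithm.

We work in the unit-cost real-number model of Section~\ref{sec:notation}, and
we do not analyze bit complexity. The bounds are stated in terms of $m$, so
oracle methods remain preferable when $m$ is much larger than $n$. We do not
claim that either exponent is optimal.

\subsection{Technique overview}

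\subsubsection{Sampling}

\paragraph{A path with a diagonal preconditioner.}
We describe a point by its slacks $s\in\R^m_{\ge0}$, scaled to equal one at
the analytic center. We anneal through measures $\mu_\beta$ that behave like
$\prod_is_i^\beta$. If $h_i$ is the mean of $s_i$, the Brascamp--Lieb
inequality bounds the covariance of $(s_i/h_i)_i$ by $O(1/\beta)$. So we never
estimate a covariance matrix. We only need $m$ means, and polylogarithmically
many samples provide them. Moreover, $\log h$ moves by $O(\sqrt m)$ in
Euclidean norm when $\beta$ is halved. Slacks move at the same speed in an
interior point method, and the same low-rank updates apply.

\paragraph{A lifted billiard.}
We replace each barrier term by an extra variable and a curved wall. The
potential becomes linear, so the Hamiltonian motion consists of parabolic arcs
and reflections. Put $\rho=\min\{1,\sqrt\beta\}$. A trajectory with
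$\Ot(m/\rho)$ reflections reduces relative entropy by a constant factor, and
each reflection costs $\Ot(m)$. Halving $\beta$ takes $\Ot(\rho\sqrt m)$
stages. The product of these three numbers is $\Ot(m^{5/2})$ for every
$\beta$.

\paragraph{Why entropy is needed.}
The preconditioner is computed from the chain that it later steers.
Conditioning on it reveals polynomially many bits about the state. A spectral
gap would need polynomially many steps to erase these bits, whereas entropy
contraction needs logarithmically many.

\subsubsection{Volume}

\paragraph{Short windows.}
For constant $\varepsilon$, the estimator needs $\Ot(m\rho^2)$ trajectories
for each halving of $\beta$. Running them one at a time would cost
$\Ot(m^3\rho)$. Instead, we cut time into windows of length $\delta$. Inside a
window we follow only the constraints that are close to being violated. At its
end, two matrix--vector products restore all the other slacks. A typical point
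has $\Ot(m\delta/\rho)$ close constraints. The cost, however, is governed by
their number at a typical \emph{collision}, and nearly parallel facets make the
two counts dependent. We bound the second count by a divergence identity with
a cutoff.

\paragraph{Sharing products between temperatures.}
Different stages use different matrices. We arrange these matrices in a binary
tree with low-rank differences along the edges. One window for all trajectories
of all stages in a halving then needs products of total cost $\Ot(m^\omega)$.
The running time is $\Ot(m^3\delta+m^\omega/\delta)$, and balancing the two
terms gives the exponent $(3+\omega)/2$.

\subsection{Related work}

\paragraph{Volume and annealing.}
Oracle algorithms first round the body; see Jia, Laddha, Lee, and Vempala
\cite{JLLV21} and the near-optimal query bounds of Liu, Peng, Stepin, and Tang
\cite{LPST26}. Cooling with a barrier in place of a quadratic appears in
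\cite{LV18,KV24}. Later samplers based on barriers improve the number of
iterations \cite{GKV24,Koo26,GSTY26}. We compare adjacent targets through the
R\'enyi identity for exponential families, as in \cite{GJL26,KV26}.

\paragraph{Billiards and Hamiltonian dynamics.}
Reflecting trajectories were proposed for sampling in \cite{GP14,PP14}. They
underlie practical volume codes \cite{CEF23,CPC22}, where storing the inner
products of facet normals is a known way to make reflections cheap.
Accelerated convergence in $L^2$ is studied in \cite{LW22,EL24}. The use of the
Brenier map to obtain accelerated decay of entropy is due to Lu \cite{Lu26},
and estimates of the form of Proposition~\ref{prop:entropy} are known for
smooth potentials \cite{MSWW26}. We claim no novelty for the smooth case, and
include its proof because we need hard walls.

\paragraph{Data structures.}
Following only nearby obstacles is the neighbor-list method of molecular
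dynamics \cite{Ver67}. Mangoubi and Vishnoi \cite{MV19} analyzed a related
idea for the ball walk, and \cite{JLLV21} used fast matrix multiplication to
batch the steps of a walk. Lazy inverse maintenance comes from linear
programming \cite{Kar84,Vai89,CLS21}. Our dyadic update rule follows
\cite{LV21}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}\label{sec:notation}

An \emph{operation} is an arithmetic operation, a comparison, an evaluation of
$\exp$ or $\log$, the extraction of the real roots of a polynomial of degree at
most four, or a draw of a uniform or Gaussian number. We assume that $m\ge3$
and that $A$ has no zero row. Since $\cP$ is bounded, $A$ has rank $n$ and
$m\ge n+1$. The norm $\norm{\cdot}$ is Euclidean, $W_2$ is the quadratic
Wasserstein distance, and logarithms of vectors are taken entrywise. For a
convex $C^1$ function $f$, put $D_f(y,x)=f(y)-f(x)-\ip{\nabla f(x),y-x}$.

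The letters $c,C$ denote positive universal constants. We set
\[
  \Lambda:=\lceil C_0\log(m/\varepsilon)\rceil,
\]
where $C_0$ is a sufficiently large universal constant. The constants $c,C$ do
not depend on $C_0$. A quantity is \emph{negligible} if it is at most
$(m\Lambda/\varepsilon)^Ce^{-c\Lambda}$. Two laws are \emph{close} if their
total variation distance is negligible.

\subsection{Useful inequalities}

We use the following standard facts. A real logconcave variable $Y$ satisfies
\begin{equation}\label{eq:one-dim}
  \Pp\bigl(|Y-\E Y|\ge t\sqrt{\Var Y}\bigr)\le e^{1-t},
  \qquad\text{and}\qquad
  \Var Y\le(\E Y)^2\ \text{ if }Y\ge0.
\end{equation}
Under a logconcave density proportional to $e^{-W}$ in dimension $N$, one has
(see \cite{FMW16})
\begin{equation}\label{eq:varentropy}
  \E W-\inf W\le N,\qquad \Var W\le N,\qquad
  \E e^{(W-\inf W)/2}\le2^N.
\end{equation}

\begin{theorem}[Brascamp--Lieb \cite{BL76}; Bobkov--Ledoux \cite{BL00}]
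\label{thm:BL}
Let $W(s)=\sum_iw(s_i)$, where $w'$ is Lipschitz and $w''\ge k$ almost
everywhere for a positive continuous function $k$. Let $\mu$ have density
proportional to $e^{-W}$ on a compact convex subset of $\R^m$, relative to its
affine hull. Then every $C^1$ function $f$ satisfies
\[
  \Var_\mu f\le\sum_i\E_\mu\bigl[(\partial_if)^2/k(s_i)\bigr].
\]
For every $\nu\ll\mu$, there is a coupling of $s\sim\mu$ and $s'\sim\nu$ with
$\E D_W(s',s)\le\KL(\nu\|\mu)$.
\end{theorem}

\subsection{Billiard flows}\label{sec:billiards}

Let $\Omega$ be a closed convex set with nonempty interior in an
$N$-dimensional Euclidean space, bounded by finitely many smooth pieces. Let
$V$ be linear, with $e^{-V}$ integrable on $\Omega$. We write $\lambda$ both
for the probability measure proportional to $e^{-V}$ on $\Omega$ and for its
density, and $\gamma$ for the standard Gaussian law of a velocity. The
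\emph{billiard flow} obeys $\ddot x=-\nabla V$ in the interior and reflects
specularly at the boundary.

The following facts are classical; see \cite{MPPP76} and
\cite[Chapter~6]{CFS82}. For almost every initial state, the flow exists for
all time and has finitely many collisions in each bounded interval. Every
collision is transversal and occurs at a smooth point of $\partial\Omega$. The
flow preserves $\lambda\otimes\gamma$. Started from this law, it satisfies the
flux formula
\begin{equation}\label{eq:flux}
  \E\sum_{\text{collision times }t\le T}\chi(x_t)
  =\frac{T}{\sqrt{2\pi}}\int_{\partial\Omega}\chi\,\lambda\,\dd\sigma,
  \qquad\chi\ge0,
\end{equation}
where $\sigma$ is surface measure.

\subsection{Lazy inverses and the analytic center}

For $d\in\R^m_{>0}$ and $D=\diag(d)$, put
\[
  \Gamma(d):=A(A^{\mathsf T}D^{-2}A)^{-1}A^{\mathsf T}.
\]
Then $D^{-1}\Gamma(d)D^{-1}$ is the orthogonal projection onto the range of
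$D^{-1}A$.

\begin{lemma}[A tree of inverses]\label{lem:tree}
Let $J\le2\Lambda^2\sqrt m$ be a power of two. Suppose that
$z^1,\ldots,z^J\in\R^m_{>0}$ arrive one at a time, and that some vectors $y^j$
satisfy
\[
  \norm{\log z^j-y^j}_\infty\le1/\Lambda,
  \qquad
  \norm{y^{j+1}-y^j}\le C\sqrt m/J.
\]
\begin{enumerate}
  \item[\textup{(i)}] When $z^j$ arrives, one can output a vector $d^j$ with
  $d^j_i/z^j_i\in[1/2,2]$ for all $i$, together with the matrix
  $\Gamma(d^j)$. The total cost is $\Ot(m^{5/2}+m^\omega)$.
  \item[\textup{(ii)}] Afterwards, given $m\times J$ matrices
  $Y_1,\ldots,Y_J$, one can compute all the products $\Gamma(d^j)Y_j$ at total
  cost $\Ot(m^\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $1,\ldots,J$ be the leaves of a complete binary tree. For a node $I$, let
$z^I$ and $y^I$ be the vectors at its leftmost leaf. At the root, put
$d^I=z^I$. For a node $I$ with parent $I'$, put
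\[
  d^I_i=
  \begin{cases}
    z^I_i&\text{if }|\log(z^I_i/z^{I'}_i)|>3/\Lambda,\\
    d^{I'}_i&\text{otherwise.}
  \end{cases}
\]
This vector is available as soon as the leftmost leaf of $I$ arrives. By
induction, $|\log(d^I_i/z^I_i)|\le3\ell/\Lambda$ at depth $\ell$, and
$3\ell/\Lambda\le\log2$ throughout the tree. A changed coordinate satisfies
$|y^I_i-y^{I'}_i|\ge1/\Lambda$, while
$\norm{y^I-y^{I'}}\le C\sqrt m\,2^{-\ell}$. Hence the set $S$ of changed
coordinates has size at most $C\Lambda^2m4^{-\ell}$.

Write $\Gamma=\Gamma(d^{I'})$, and let $\Delta$ be the diagonal matrix with
entries $(d^I_i)^{-2}-(d^{I'}_i)^{-2}$ for $i\in S$. The Woodbury identity
gives
\begin{equation}\label{eq:woodbury}
  \Gamma(d^I)=\Gamma-\Gamma_{\cdot S}\,\Delta\,
  (\mathrm{Id}+\Gamma_{SS}\Delta)^{-1}\,\Gamma_{S\cdot}.
\end{equation}
Splitting into square blocks, this costs $O(m^2(1+|S|)^{\omega-2})$. Depth
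$\ell$ therefore costs $\Ot(2^\ell m^2(1+m4^{-\ell})^{\omega-2})$. For
$2^\ell\le\sqrt m$, these bounds are comparable to a geometric sequence running
from $m^\omega$ to $m^{5/2}$. Each remaining depth costs $\Ot(Jm^2)$. This
proves (i).

For (ii), store the correction in \eqref{eq:woodbury} as a product of an
$m\times|S|$ and an $|S|\times m$ matrix. The matrix at a leaf is the matrix at
the root plus the corrections on the path to that leaf. Applying the root
matrix to all $J^2=\Ot(m)$ columns costs $\Ot(m^\omega)$. At depth $\ell$, put
$q=\lceil m2^{-\ell}\rceil$. Each correction has $|S|=\Ot(q)$ and is applied to
$J^22^{-\ell}=\Ot(q)$ columns, at cost $\Ot(mq^{\omega-1})$. The $2^\ell$ nodes
at this depth together cost $\Ot(m^2q^{\omega-2})\le\Ot(m^\omega)$.
\end{proof}

We begin both algorithms by finding a point $x_*$ at which the logarithmic
barrier of $\cP$ has Newton decrement at most $1/m$. Standard path following
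from $x_0$ does this in $O(\sqrt m\log(mR/r))$ Newton steps, each of which
changes the vector of log-slacks by $O(1)$ in norm
\cite[Section~4.2]{Nes04}. As in \cite{Vai89}, the total cost is
$\Ot(m^{5/2}+m^\omega)$. Indeed, apply Lemma~\ref{lem:tree}(i) to the slacks in
blocks of $\Theta(\sqrt m)$ steps. Together with a fixed left inverse of $A$,
it provides a constant-factor preconditioner for each Newton system, which can
then be solved to inverse polynomial accuracy in $\Ot(m^2)$ operations.

Rescale the inequalities so that every slack equals one at $x_*$. From now on,
$A$ and $b$ denote the rescaled data, $E$ is the range of $A$, and $\Pi_E$ is
the orthogonal projection onto $E$. The map $x\mapsto b-Ax$ sends $\cP$ onto
\[
  K:=(\one+E)\cap\R^m_{\ge0},
  \qquad\text{and}\qquad
  \vol(\cP)=\frac{\vol_n(K)}{\sqrt{\det(A^{\mathsf T}A)}}.
\]
The determinant and the inverse map cost $O(m^\omega)$, so it suffices to work
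with $K$. The Newton decrement at $x_*$ equals $\norm{\Pi_E\one}$. Hence
\begin{equation}\label{eq:center}
  \norm{\Pi_E\one}\le1/m,
  \qquad\text{and}\qquad
  \sum_is_i\le2m\quad\text{for all }s\in K.
\end{equation}
The second bound follows from
$\sum_is_i-m=\ip{\Pi_E\one,s-\one}\le(\sum_is_i+\sqrt m)/m$.

\section{The sampling bound}\label{sec:sampling}

\begin{theorem}[Sampling]\label{thm:sampling}
A point within total variation distance $\varepsilon$ of the uniform law on
$K$ can be generated in $\Ot(m^{5/2}+m^\omega)$ expected operations.
\end{theorem}

\subsection{Estimates along the barrier path}

We use a piecewise quadratic substitute for $s-1-\log s$, so that collision
times will be roots of polynomials. Define a $C^1$ function $\phi$ on
$[0,\infty)$ by $\phi(1)=\phi'(1)=0$ and
\[
  \phi''(s)=16^{-j}
  \quad\text{when }\max\{s,1/m\}\in[4^j/2,\,2\cdot4^j),\quad j\in\mathbb Z.
\]
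Write $\hat s=s+1/m$. Then $c\hat s^{-2}\le\phi''(s)\le C\hat s^{-2}$, and
$\phi(s)=(s-1)^2/2$ on $[1/2,2]$. For $\beta\ge0$, set
\[
  U(s):=\sum_i\phi(s_i),\qquad
  Z(\beta):=\int_Ke^{-\beta U},\qquad
  \dd\mu_\beta:=Z(\beta)^{-1}e^{-\beta U}\,\dd s\ \text{ on }K.
\]
Thus $\mu_0$ is uniform and $Z(0)=\vol_n(K)$. Since $\phi(s)\le C(s+\log m)$,
\eqref{eq:center} gives $0\le U\le m\Lambda$ on $K$. For $\beta>0$, put
\[
  h(\beta):=\E_\beta s,\qquad
  \rho:=\min\{1,\beta^{1/2}\},\qquad
  \tau:=\min\{1,\beta^{-1/2}\}=\rho/\sqrt\beta.
\]

\begin{lemma}[Differential estimates]\label{lem:path}
For every $\beta>0$ and every $i$,
\begin{gather}
  h_i\ge1/m,\qquad
  \Var_\beta(s_i)\le C\tau^2h_i^2,\qquad
  \Var_\beta(\beta U)\le Cm\rho^2,\label{eq:variances}\\
  \left\|\frac{\dd\log h}{\dd\log\beta}\right\|\le C\sqrt m,
  \qquad
  \left|\frac{\dd\log h_i}{\dd\log\beta}\right|\le C\tau\rho\sqrt m.
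  \label{eq:drift}
\end{gather}
\end{lemma}

\begin{proof}
The measure $\mu_\beta$ is a mixture of uniform measures on convex sets that
contain $\one$. At the centroid of an $n$-dimensional convex body, a
nonnegative affine function is at least $1/(n+1)$ times its maximum. Hence
$h_i\ge1/(n+1)\ge1/m$. By \eqref{eq:one-dim}, it follows that
$\E_\beta\hat s_i^2\le Ch_i^2$. Theorem~\ref{thm:BL} now gives
\begin{equation}\label{eq:covariance}
  \Var_\beta\Bigl(\sum_i\xi_is_i/h_i\Bigr)\le\frac C\beta\norm\xi^2,
  \qquad\xi\in\R^m.
\end{equation}
Together with \eqref{eq:one-dim}, this proves the bound on $\Var_\beta(s_i)$.

Let $\alpha=\lim_{s\to\infty}\phi'(s)\le C$, so that
$|\phi'(s)-\alpha|\le C/\hat s$. On $\one+E$, the function $U$ differs by a
constant from
\[
  f(s)=\sum_i\bigl(\phi(s_i)-\alpha s_i\bigr)+\alpha\ip{\Pi_E\one,s}.
\]
By \eqref{eq:center}, $|\partial_if|\le C/\hat s_i$ on $K$.
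Theorem~\ref{thm:BL} yields $\Var_\beta(\beta U)\le Cm\beta$. Also
$\Var_\beta(\beta U)\le n$ by \eqref{eq:varentropy}. This proves
\eqref{eq:variances}.

Finally, $\dd h/\dd\log\beta=-\Cov_\beta(s,\beta U)$. Cauchy--Schwarz, with
\eqref{eq:covariance} and \eqref{eq:variances}, gives both bounds in
\eqref{eq:drift}.
\end{proof}

\subsection{Entropy decay for billiards}

In this subsection, $\Omega$, $V$, and $\lambda$ are as in
Section~\ref{sec:billiards}.

\begin{proposition}[Entropy decay]\label{prop:entropy}
Let $\nu$ have bounded density with respect to $\lambda$. Start the billiard
from $\nu\otimes\gamma$, and let $\nu_t$ be the law of its position at time
$t$. For every $T>0$,
\begin{equation}\label{eq:entropy}
  \int_0^T\frac{2(T-t)}{T^2}\,\KL(\nu_t\|\lambda)\,\dd t
  \le\frac23\KL(\nu\|\lambda)+\frac{W_2^2(\nu,\lambda)}{3T^2}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: smooth potentials.}
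First let $\lambda=e^{-V}$ be a probability density on all of $\R^N$, where $V$
is smooth and convex with bounded Hessian, and let the flow be
$\ddot x=-\nabla V(x)$. Suppose that the initial density of $(x,v)$ with
respect to $\lambda\otimes\gamma$ is smooth, positive, even in $v$, and
constant outside a compact set. Let $H$ be its relative entropy. The flow
preserves $H$. By conservation of energy, the density remains constant outside
one fixed compact set.

Let $u_t(x)$ and $\Theta_t(x)$ be the conditional mean and covariance of $v$
given $x$ at time $t$. They are smooth, and equal $0$ and $\mathrm{Id}$ outside
a compact set. Put $H_x(t)=\KL(\nu_t\|\lambda)$. The chain rule and the
maximum-entropy property of Gaussians give
\begin{equation}\label{eq:velocity-entropy}
  \E_{\nu_t}\bigl[\norm{u_t}^2+\Tr\Theta_t-N-\log\det\Theta_t\bigr]
  \le2\bigl(H-H_x(t)\bigr).
\end{equation}
Integrating the Liouville equation against $1$ and $v$ gives
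\[
  \partial_t\nu_t+\dv(\nu_tu_t)=0,
  \qquad
  \partial_tu_t+(u_t\cdot\nabla)u_t
  =-\nabla V-\nu_t^{-1}\dv(\nu_t\Theta_t).
\]

Fix $t$, and let $S$ be the Brenier map from $\nu_t$ to $\lambda$. Let
$G_\eta$ be the flow of the vector field $u$ from time $t$ to time $t+\eta$.
It pushes $\nu_t$ to $\nu_{t+\eta}$. Therefore
\[
  \Phi(t+\eta):=\tfrac12W_2^2(\nu_{t+\eta},\lambda)
  \le F(\eta):=\tfrac12\E_{\nu_t}\norm{G_\eta(x)-S(x)}^2,
\]
with equality at $\eta=0$. Dropping the subscript $t$, we have
$F'(0)=\E_\nu\ip{u,x-S}$ and
\[
  F''(0)=\E_\nu\norm u^2+\E_\nu\ip{\nabla V,S-x}
  -\int\ip{\dv(\nu\Theta),x-S}\,\dd x.
\]
By convexity, the second term is at most $\E_\lambda V-\E_\nu V$. In the third
term we integrate by parts. A cutoff at infinity is harmless because
$\E_\nu\norm{x-S}<\infty$. The distributional derivative of $S$ is a positive
semidefinite measure, and we may discard its singular part. Writing $\nabla S$
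for the absolutely continuous part, we bound the third term, including its
sign, by
\[
  \E_\nu\bigl[\Tr\Theta-\Tr(\Theta\nabla S)\bigr]
  \le\E_\nu\bigl[\Tr\Theta-N-\log\det\Theta-\log\det\nabla S\bigr].
\]
The Jacobian equation $\nu=\lambda(S)\det\nabla S$ \cite{McC97} shows that
\[
  \E_\lambda V-\E_\nu V-\E_\nu\log\det\nabla S=-H_x(t).
\]
With \eqref{eq:velocity-entropy}, we obtain $F''(0)\le2H-3H_x(t)$.

Thus, at every $t\in\R$, the continuous function $\Phi$ is touched from above
by a smooth function whose second derivative is at most $2H-3H_x(t)$. It
follows that $\Phi$ minus a second antiderivative of $2H-3H_x$ is concave. At
$t=0$ we have $u=0$, so the touching function has derivative zero. Hence
\[
  0\le\Phi(T)\le\Phi(0)+\int_0^T(T-t)\bigl(2H-3H_x(t)\bigr)\,\dd t.
\]
This rearranges to \eqref{eq:entropy}, with $H$ in place of
$\KL(\nu\|\lambda)$ and with $\nu=\nu_0$.

\emph{Step 2: hard walls.}
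Return to the billiard, and consider the convex potentials
$V+\frac k2\dist(\cdot,\Omega)^2$. Near a transversal collision at a smooth
point, the penetration depth $y$ of their trajectories obeys
$\ddot y=-ky+O(1)$. The particle therefore returns to $\Omega$ after time
$O(k^{-1/2})$, with its velocity reflected up to an error $O(k^{-1/2})$. Almost
every billiard trajectory has finitely many collisions on $[0,T]$, all of this
kind. So the positions converge to those of the billiard for almost every
initial state. For each $k$ the force is Lipschitz. Mollifying at a
sufficiently fine scale thus gives smooth convex potentials $V_k$ with the same
convergence property. By dominated convergence, their Gibbs measures
$\lambda_k$ tend to $\lambda$ in total variation and in $W_2$.

Choose uniformly bounded initial densities as in Step 1 that converge almost
everywhere to $(\dd\nu/\dd\lambda)(x)$ on $\Omega\times\R^N$. The right-hand
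sides of the inequalities from Step 1 converge to the right-hand side of
\eqref{eq:entropy}. For each $t$, the laws of the positions converge weakly to
$\nu_t$. Joint lower semicontinuity of relative entropy and Fatou's lemma
finish the proof.
\end{proof}

\subsection{The lifted chain}\label{sec:lift}

Fix $\beta>0$. Call $z\in\R^m_{>0}$ \emph{accurate} if
$|\log(z_i/h_i)|\le\tau/\Lambda$ for every $i$. Fix an accurate $z$, and a
vector $d$ with $d_i/z_i\in[1/2,2]$. Define
\[
  I_i:=\{s\ge0:|s-z_i|\le\Lambda\tau z_i\},
  \qquad
  \psi_i(s):=\beta D_\phi(s,z_i).
\]
Let $\bar\mu$ be $\mu_\beta$ conditioned on the box $\prod_iI_i$. By
\eqref{eq:one-dim} and \eqref{eq:variances}, the complement of the box has
negligible $\mu_\beta$-measure.

Introduce $u\in\R^m$, and group the variables into planar \emph{blocks}
\[
  x_i:=\bigl(\sqrt\beta\,s_i/d_i,\ u_i\bigr),
  \qquad
  B_i:=\{x_i:s_i\in I_i,\ u_i\ge\psi_i(s_i)\}.
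\]
The lifted domain and potential are
\[
  \Omega:=\{x:s\in\one+E,\ x_i\in B_i\text{ for all }i\},
  \qquad
  V:=\sum_i\bigl(u_i+\beta\phi'(z_i)s_i\bigr).
\]
The domain has dimension $N=n+m$ and inherits the Euclidean structure of
$\R^{2m}$. Under $\lambda\propto e^{-V}$, the vector $s$ has law $\bar\mu$. The
gaps $u_i-\psi_i(s_i)$ are standard exponentials, independent of each other and
of $s$. Let $\bar x$ be the mean of $\lambda$.

One \emph{step} of the chain acts on a point $s$ as follows. Draw the $m$
exponential gaps and a Gaussian velocity. Run the billiard for a time with
density $2(T-t)/T^2$ on $[0,T]$, where $T:=\Lambda^2$. Then discard everything
except $s$. A step preserves $\bar\mu$. A \emph{run} consists of $\Lambda$
steps.

\begin{lemma}[Geometry of the lift]\label{lem:lift}
Each $B_i$ contains the disc of radius $a:=\rho/16$ about $\bar x_i$. Moreover,
let $\nu\ll\bar\mu$, and let $\nu^+$ be its lift by independent exponential
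gaps. Then
\[
  W_2^2(\nu^+,\lambda)\le C\Lambda^3\,\KL(\nu\|\bar\mu).
\]
\end{lemma}

\begin{proof}
Conditioning on the box moves the mean of $s_i$ by a negligible multiple of its
standard deviation. Hence $|\E_{\bar\mu}s_i-z_i|\le\tau z_i/8$. On the disc,
$s_i$ is within $ad_i/\sqrt\beta\le\tau z_i/8$ of this mean. So
$|s_i-z_i|\le\tau z_i/4$, and in particular $s_i\in I_i$. Since
$\phi''(s)\le4/s^2\le16/z_i^2$ in this range,
$\psi_i(s_i)\le\beta\tau^2/2\le1/2$. On the other hand $\E_\lambda u_i\ge1$, so
$u_i\ge15/16$ on the disc. This proves the first claim.

For $s\in I_i$ we have $\hat s\le C\Lambda z_i$, because $z_i\ge1/(2m)$. Also
\[
  |\psi_i'(s)|=\beta\left|\int_{z_i}^s\phi''\right|
  \le\frac{C\beta|s-z_i|}{\hat s\,z_i}
  \le\frac{C\Lambda\sqrt\beta}{\hat s}.
\]
Couple $s\sim\bar\mu$ and $s'\sim\nu$ by Theorem~\ref{thm:BL}, and lift both
with the same gaps. Put $y_i=\log(\hat s'_i/\hat s_i)$. The preceding bounds
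give $\norm{x_i-x_i'}\le C\Lambda\sqrt\beta\,|y_i|$. Since $|y_i|\le\Lambda$ by
\eqref{eq:center},
\[
  D_\phi(s'_i,s_i)\ge c\,(e^{y_i}-1-y_i)\ge c\,y_i^2/\Lambda.
\]
Thus $\norm{x-x'}^2\le C\Lambda^3D_{\beta U}(s',s)$. Taking expectations proves
the second claim.
\end{proof}

\begin{lemma}[Forgetting a record]\label{lem:forget}
Let $X$ have law at most $3\bar\mu$. Let $\cR$ be a random variable,
arbitrarily dependent on $X$, with at most $\exp((m\Lambda/\varepsilon)^C)$
values. Let $Y$ be the output of a run from $X$ with fresh randomness. Then the
law of $(\cR,Y)$ is close to $\operatorname{Law}(\cR)\otimes\mu_\beta$.
\end{lemma}

\begin{proof}
Lifting preserves relative entropy. Averaging over time and discarding
coordinates do not increase it. By Proposition~\ref{prop:entropy} and
Lemma~\ref{lem:lift}, one step therefore multiplies $\KL(\nu\|\bar\mu)$ by at
most $2/3+C/\Lambda\le3/4$, for every $\nu$ of bounded density. The conditional
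laws of $X$ given $\cR$ have bounded density, and steps preserve this property.
Their average relative entropy equals
\[
  I(\cR;X)+\KL(\operatorname{Law}(X)\|\bar\mu)
  \le(m\Lambda/\varepsilon)^C+\log3,
\]
where $I$ denotes mutual information. After $\Lambda$ steps, this average is
negligible. Apply Pinsker's inequality, and recall that $\bar\mu$ is close to
$\mu_\beta$.
\end{proof}

We now turn to the cost. Let $\Pi$ be the orthogonal projection of $\R^{2m}$
onto the directions of the affine hull of $\Omega$. It acts as
$D^{-1}\Gamma(d)D^{-1}$ on the first coordinates of the blocks, and as the
identity on the second coordinates.

\begin{lemma}[Direct simulation]\label{lem:direct}
Suppose that $\Gamma(d)$ is stored. From an initial law at most $3\bar\mu$, a
run takes $\Ot(m^2/\rho)$ expected operations.
\end{lemma}

\begin{proof}
The initial velocity of a step and the constant acceleration
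$g=-\Pi\nabla V$ each need one product with $\Pi$. Between collisions, every
block moves on a curve of degree at most two. The boundary of $B_i$ consists of
$\Ot(1)$ linear or quadratic pieces. So the next exit time of a block is found
by solving $\Ot(1)$ equations of degree at most four.

Suppose that block $i$ reaches its boundary. Let $e\in\R^{2m}$ be an outer
normal of $B_i$ there, placed in block $i$. Since $\ip{e,x-\bar x}>0$, the
vector $\Pi e$ is nonzero, and it is an outer normal of $\Omega$. At a smooth
point this direction is unique, so ties between blocks may be broken
arbitrarily. The reflection is
\begin{equation}\label{eq:reflection}
  v\longmapsto v+\Pi p,
  \qquad
  p=-\frac{2\ip{v,e}}{\ip{e,\Pi e}}\,e.
\end{equation}
It uses two columns of $\Pi$. Thus each collision costs $\Ot(m)$.

By Lemma~\ref{lem:lift}, the unit outer normal $\mathbf n$ of $\Omega$
satisfies $\ip{x-\bar x,\mathbf n}\ge a$. Since $V$ is linear, the divergence
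theorem gives
\[
  a\int_{\partial\Omega}\lambda\,\dd\sigma
  \le\int_\Omega\dv\bigl((x-\bar x)\lambda\bigr)
  =\E_\lambda\bigl[N+V(\bar x)-V(x)\bigr]=N.
\]
Every step starts from a law at most $3\bar\mu$. By \eqref{eq:flux}, it has at
most $3TN/a=\Ot(m/\rho)$ collisions in expectation.
\end{proof}

\subsection{The annealing schedule}\label{sec:schedule}

Put $\beta_0=m\Lambda$. The \emph{level} with top $t$ consists of the values
$t2^{-i/J}$ for $1\le i\le J$. Here $J$ is the least power of two that is at
least $\Lambda^2\max\{1,\rho\sqrt m\}$, with $\rho$ evaluated at $t$. We use
the levels with tops $\beta_0,\beta_0/2,\beta_0/4,\ldots$, and stop at the
first level whose last value is at most $1/(m\Lambda)$. List all values as
$\beta_0>\beta_1>\cdots>\beta_M$, and put $\beta_{M+1}=0$. There are
$O(\log(m\Lambda))$ levels. Within a level, $\rho$ and $\tau$ vary by constant
factors. Since $\beta_M\ge1/(2m\Lambda)$, we have
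\begin{equation}\label{eq:J}
  J=\Ot(\rho\sqrt m),
  \qquad\text{and}\qquad
  0\le\beta_MU\le1\ \text{ on }K.
\end{equation}

\begin{lemma}[Adjacent targets]\label{lem:adjacent}
The following statements hold.
\begin{enumerate}
  \item[\textup{(a)}] For $1\le j\le M$, the event
  $\dd\mu_{\beta_{j-1}}/\dd\mu_{\beta_j}>2$ has negligible probability under
  $\mu_{\beta_{j-1}}$.
  \item[\textup{(b)}] For $0\le j\le M$, the weight
  $w_j:=e^{(\beta_j-\beta_{j+1})U}$ has mean $Z(\beta_{j+1})/Z(\beta_j)$ under
  $\mu_{\beta_j}$. Its variance is at most the square of its mean.
  \item[\textup{(c)}] The law $\mu_{\beta_0}$ is close to the Gaussian with
  mean $\one$ and covariance $\Pi_E/\beta_0$. Up to a negligible relative
  error, $Z(\beta_0)=(2\pi/\beta_0)^{n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F=\log Z$, so that $F''(\beta)=\Var_\beta U$. Let $\beta$ and $\beta+\eta$
be adjacent positive values of the schedule, in either order. Then
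$|\eta|\le C\beta/J$. For $1\le q\le\Lambda$, Taylor's formula and
\eqref{eq:variances} give
\[
  \log\E_\beta\Bigl(\frac{\dd\mu_{\beta+\eta}}{\dd\mu_\beta}\Bigr)^q
  =F(\beta+q\eta)-qF(\beta+\eta)+(q-1)F(\beta)
  \le\frac{Cq^2m\rho^2}{J^2}\le\log2.
\]
Taking $q=\Lambda$ and using Markov's inequality proves (a). Taking $q=2$
proves (b) for $j<M$. For $j=M$, use $1\le w_M\le e$.

The set $\{U\le1/8\}$ is the ball of radius $1/2$ about $\one$ in $\one+E$. On
this ball, $U=\norm{s-\one}^2/2$. By \eqref{eq:varentropy}, its complement has
probability at most $2^ne^{-\beta_0/16}$, both under $\mu_{\beta_0}$ and under
the Gaussian. This proves (c).
\end{proof}

\paragraph{The procedure.}
The procedure has parameters $k_0,\ldots,k_M\le(m\Lambda/\varepsilon)^C$, which
will be zero for sampling. Stage $j$ produces $\Lambda^5$ \emph{pilot} outputs,
$k_j$ \emph{volume} outputs, and one \emph{continuation} output $X_j$. Pilot
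and volume outputs are rounded down entrywise to multiples of $2^{-\Lambda}$,
by binary search, and only the rounded points are kept. Stage $0$ draws its
outputs from the Gaussian in Lemma~\ref{lem:adjacent}(c). Stage $j\ge1$ does
the following.
\begin{enumerate}
  \item Let $z^j$ be the average of the pilot outputs of stage $j-1$.
  \item Obtain $d^j$ and $\Gamma(d^j)$ from Lemma~\ref{lem:tree}, with one tree
  for each level.
  \item Produce every output by an independent run from $X_{j-1}$, using the
  chain with parameters $(\beta_j,z^j,d^j)$.
\end{enumerate}
The procedure aborts if an instruction is undefined, for instance if $X_{j-1}$
lies outside the box. Let $\cR_j$ be the record of all rounded outputs up to
stage $j$, and let $\bar\mu_j$ be the truncated measure at stage $j$. Under the
\emph{ideal law}, all outputs are independent, and those of stage $j$ have law
$\mu_{\beta_j}$ before rounding.

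\begin{proposition}[Correctness of the procedure]\label{prop:anneal}
For every $j$, the law of $(\cR_j,X_j)$ is close to the ideal law. For
$j\ge1$, the law of $(\cR_{j-1},X_{j-1})$ is also close to a law with the
following two properties: the vectors $z^1,\ldots,z^j$ are accurate at
$\beta_1,\ldots,\beta_j$, and the conditional law of $X_{j-1}$ given
$\cR_{j-1}$ is at most $3\bar\mu_j$.
\end{proposition}

\begin{proof}
For $j=0$, use Lemma~\ref{lem:adjacent}(c). We show that every later stage adds
a negligible error. This suffices, because there are $\Ot(\sqrt m)$ stages. So
assume that $(\cR_{j-1},X_{j-1})$ has the ideal law.

By \eqref{eq:one-dim}, \eqref{eq:variances}, and Bernstein's inequality, the
average of $\Lambda^5$ rounded samples satisfies
\[
  \bigl|\log\bigl(z^j_i/h_i(\beta_{j-1})\bigr)\bigr|\le C\tau/\Lambda^2
  \qquad\text{for all }i,
\]
except with negligible probability. By \eqref{eq:drift}, $\log h_i$ changes by
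at most $C\tau/\Lambda^2$ between $\beta_{j-1}$ and $\beta_j$. Hence $z^j$ is
accurate, and the same argument applies to the earlier vectors. Condition on a
record $\cR_{j-1}$ for which all of them are accurate. This fixes the chain at
stage $j$, and $X_{j-1}$ still has law $\mu_{\beta_{j-1}}$.

Now condition $X_{j-1}$ on lying in the box and on
$\dd\mu_{\beta_{j-1}}/\dd\mu_{\beta_j}\le2$. By Lemma~\ref{lem:adjacent}(a),
this changes its law negligibly, and the new law is at most $3\bar\mu_j$. This
proves the second assertion.

Order the runs of stage $j$ so that the continuation run comes last. Apply
Lemma~\ref{lem:forget} to each run in turn, with $\cR$ equal to the rounded
outputs of the preceding runs of this stage. By \eqref{eq:center}, a rounded
point has at most $(2^{\Lambda+2}m)^m$ values, so the lemma applies. At a
negligible cost, each output may therefore be replaced by an independent sample
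from $\mu_{\beta_j}$. This proves the first assertion.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:sampling}]
Run the procedure with all $k_j=0$. At stage $M$, make $\Lambda$ further runs
from $X_{M-1}$. Accept an output $Y$ with probability $e^{\beta_MU(Y)-1}$,
which lies in $[1/e,1]$ by \eqref{eq:J}, and return the first accepted output.
For independent samples from $\mu_{\beta_M}$, this is exact rejection sampling
for $\mu_0$, and it fails with negligible probability. Apply
Proposition~\ref{prop:anneal} and then Lemma~\ref{lem:forget}, with $\cR$ equal
to the earlier acceptance decisions. They show that the returned point has law
close to $\mu_0$.

When all $z^j$ are accurate, \eqref{eq:drift} shows that Lemma~\ref{lem:tree}
applies with $y^j=\log h(\beta_j)$. The matrices of a level then cost
$\Ot(m^{5/2}+m^\omega)$. Under the second law in
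Proposition~\ref{prop:anneal}, Lemma~\ref{lem:direct} applies to every run. By
\eqref{eq:J}, the runs of a level have expected cost
\[
  J\cdot\Ot(m^2/\rho)=\Ot(m^{5/2}).
\]
Let $Q=\Ot(m^{5/2}+m^\omega)$ be the sum of these bounds over all levels and
stage $0$.

It remains to control the cost on the exceptional events. Abort after
$100Q/\varepsilon$ operations, and return $\one$ whenever the algorithm aborts.
The exceptional events then contribute a negligible multiple of
$Q/\varepsilon$, so the expected cost is at most $2Q$. By Markov's inequality,
the limit is reached with probability at most $\varepsilon/50$. The total
variation error is therefore at most $\varepsilon$.
\end{proof}

\section{The volume bound}\label{sec:volume}

The volume outputs do not influence the rest of the procedure. We may
therefore postpone their runs and simulate them together.

\begin{theorem}[Volume]\label{thm:volume}
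A number that lies in $(1\pm\varepsilon)\vol_n(K)$ with probability at least
$3/4$ can be computed in $\Ot(m^{(3+\omega)/2}\varepsilon^{-2})$ expected
operations.
\end{theorem}

\subsection{Nearby walls at a collision}

Fix one lifted system from Section~\ref{sec:lift}. Define the \emph{depth} of
block $i$ by
\[
  \zeta_i(x):=1-\inf\{t>0:x_i-\bar x_i\in t(B_i-\bar x_i)\}\in[0,1],
  \qquad x\in\Omega.
\]
By convexity and Lemma~\ref{lem:lift}, the function $\zeta_i$ is Lipschitz and
\begin{equation}\label{eq:depth}
  \dist(x_i,\partial B_i)\ge a\,\zeta_i(x).
\end{equation}
The next estimate involves the whole boundary of $\Omega$, including the walls
of all the other blocks.

\begin{lemma}[Boundary estimate]\label{lem:boundary}
For every $i$ and every $\theta>0$,
\[
  \int_{\partial\Omega\cap\{\zeta_i\le\theta\}}\lambda\,\dd\sigma
  \le\frac{8N\theta+4}{a}.
\]
\end{lemma}

\begin{proof}
Let $f$ be the density of $x_i$ under $\lambda$. It is logconcave, so
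$\log f(\bar x_i)\ge\E\log f(x_i)$. For $0<t<1$, a change of variables,
logconcavity, and Jensen's inequality give
\[
  \lambda\{\zeta_i\ge t\}
  =(1-t)^2\int_{B_i}f\bigl((1-t)y+t\bar x_i\bigr)\,\dd y
  \ge(1-t)^2\,\E\Bigl(\frac{f(\bar x_i)}{f(x_i)}\Bigr)^t
  \ge(1-t)^2.
\]
Hence $\lambda\{\zeta_i<t\}\le2t$ for all $t>0$.

Put $\chi=\min\{1,(2-\zeta_i/\theta)_+\}$. This function equals one where
$\zeta_i\le\theta$, and vanishes where $\zeta_i\ge2\theta$. The function
$1-\zeta_i$ is homogeneous of degree one about $\bar x$. Therefore
$\ip{\nabla\chi,x-\bar x}\le1/\theta$ almost everywhere. By
\eqref{eq:varentropy} and the linearity of $V$, we also have
$V(\bar x)-V(x)\le N$ on $\Omega$. The divergence theorem now yields
\begin{align*}
  a\int_{\partial\Omega}\chi\,\lambda\,\dd\sigma
  &\le\int_\Omega\dv\bigl(\chi\,(x-\bar x)\,\lambda\bigr)\\
  &=\E_\lambda\Bigl[\chi\,\bigl(N+V(\bar x)-V(x)\bigr)
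    +\ip{\nabla\chi,x-\bar x}\Bigr]\\
  &\le\Bigl(2N+\frac1\theta\Bigr)\lambda\{\zeta_i<2\theta\}
  \le8N\theta+4.\qedhere
\end{align*}
\end{proof}

\subsection{Simulation in short windows}

\begin{lemma}[Windowed simulation]\label{lem:window}
Let $1/m\le\delta\le1$. Suppose that $\Gamma(d)$ is stored and that the initial
law is at most $3\bar\mu$. Outside an event of negligible probability, a run
can be simulated exactly with $\Ot(1/\delta)$ successive products of
$\Gamma(d)$ with a vector. Outside the same event, the other operations have
expected number
\[
  \Ot\Bigl(\frac m\delta+\frac m\rho+\frac{m^2\delta}{\rho^2}\Bigr).
\]
\end{lemma}

\begin{proof}
It suffices to treat one step started from $\bar\mu$, at the price of a factor
$3\Lambda$ in probabilities and expectations. Two products give the initial
velocity and the acceleration $g$. Cover $[0,T]$ by $\lceil T/\delta\rceil$
windows of length $\delta$.

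At any fixed time, the velocity $v_i$ of a block is a centered planar Gaussian
with covariance at most the identity. So $\E e^{\norm{v_i}^2/4}\le2$. By
Jensen's inequality, block $i$ travels a distance of at least $\Lambda\delta$
in a given window with probability at most $2e^{-\Lambda^2/4}$. We exclude the
negligible event that this happens for some block and some window.

At the start of a window, call block $i$ \emph{active} if the square
$x_i+[-\Lambda\delta,\Lambda\delta]^2$ is not contained in the interior of
$B_i$. By convexity it suffices to test the four corners, so all blocks are
classified in $\Ot(m)$ operations. An inactive block does not reach its
boundary during the window.

We follow the positions and velocities of the active blocks only. The impulse
$p$ in \eqref{eq:reflection} is determined by the colliding block. Its effect
on any other block is read from $O(1)$ entries of $\Pi$. Thus each collision,
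including the search for the next one, costs $\Ot(1)$ per active block. Suppose
that the window starts at time $0$ and has impulses $p_l$ at times $t_l$. At
its end, the full state is
\begin{align*}
  v(\delta)&=v(0)+\delta g+\Pi\sum_lp_l,\\
  x(\delta)&=x(0)+\delta v(0)+\frac{\delta^2}2g+\Pi\sum_l(\delta-t_l)p_l.
\end{align*}
This needs two products with $\Gamma(d)$. The last window is shortened to end
at the sampled time.

An active block stays within distance $3\Lambda\delta$ of $\partial B_i$
throughout its window. By \eqref{eq:depth}, it has
$\zeta_i\le\theta:=3\Lambda\delta/a$ at every collision in that window. By
\eqref{eq:flux} and Lemma~\ref{lem:boundary}, the expected sum over all
collisions of the number of active blocks is at most
\[
  T\sum_{i=1}^m\int_{\partial\Omega\cap\{\zeta_i\le\theta\}}\lambda\,\dd\sigma
  \le\frac{Tm(8N\theta+4)}a
  =\Ot\Bigl(\frac{m^2\delta}{\rho^2}+\frac m\rho\Bigr).
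\]
Adding $\Ot(m)$ for each window proves the lemma.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Put $k=\lceil\Lambda/\varepsilon^2\rceil$. Run the procedure with $k_0=k$, and
with $k_j=Jk$ for every stage in a level of size $J$. Let $\bar w_j$ be the
average of $w_j$ over the volume outputs of stage $j$. Return
\[
  \widehat Z:=(2\pi/\beta_0)^{n/2}\prod_{j=0}^M\bar w_j.
\]

\emph{Accuracy.}
First consider ideal outputs without rounding. By
Lemma~\ref{lem:adjacent}(b), the product of the $\bar w_j$ has mean
$Z(0)/Z(\beta_0)$. Its variance, divided by its squared mean, is at most
\[
  \prod_j\Bigl(1+\frac1{k_j}\Bigr)-1
  \le\exp\Bigl(\frac{C\log(m\Lambda)}k\Bigr)-1
  \le\frac{\varepsilon^2}{100}.
\]
By Chebyshev's inequality, its relative error exceeds $\varepsilon/2$ with
probability at most $1/25$. Since $|\phi'|\le Cm$, rounding changes each
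$\log w_j$ by at most $C\beta_0m^22^{-\Lambda}$, which is negligible. Now apply
Lemma~\ref{lem:adjacent}(c) and Proposition~\ref{prop:anneal}. They show that
$\widehat Z\in(1\pm\varepsilon)Z(0)$ with probability at least $9/10$.

\emph{Cost.}
First perform all pilot and continuation runs, and store the points $X_j$, the
vectors $z^j$, and the trees. As in the proof of Theorem~\ref{thm:sampling},
this costs $\Ot(m^{5/2}+m^\omega)$. The volume outputs of stage $0$ cost
$\Ot(m^2/\varepsilon^2)$.

Fix a level. Divide its volume runs into $k$ batches, each containing $J$ runs
from each of the $J$ stages. Simulate the runs of a batch side by side, using
Lemma~\ref{lem:window}. In one round, every run advances until it requests its
next matrix--vector product. Lemma~\ref{lem:tree}(ii) then answers all requests
at cost $\Ot(m^\omega)$. There are $\Ot(1/\delta)$ rounds. Since
$J^2=\Ot(m\rho^2)$ by \eqref{eq:J}, the expected cost of a batch is
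\[
  \Ot\left(\frac{m^\omega}\delta
  +J^2\Bigl(\frac m\delta+\frac m\rho+\frac{m^2\delta}{\rho^2}\Bigr)\right)
  =\Ot\Bigl(\frac{m^\omega}\delta+m^3\delta\Bigr).
\]
Here we apply Lemma~\ref{lem:window} to each run separately, under the second
law in Proposition~\ref{prop:anneal}. This estimate needs no independence
between the runs.

Choose $\delta=m^{(\omega-3)/2}$. A batch then costs $\Ot(m^{(3+\omega)/2})$,
and there are $\Ot(\varepsilon^{-2})$ batches over all levels. Since
$2<\omega\le3$, this dominates the other costs. Let $Q$ be the resulting total.
As before, abort after $100Q/\varepsilon$ operations. This bounds the cost on
the exceptional events, including those of Lemma~\ref{lem:window}, and keeps
the success probability above $3/4$.
\end{proof}

Together with the reduction from $\cP$ to $K$ in Section~\ref{sec:prelim},
Theorems~\ref{thm:sampling} and~\ref{thm:volume} prove Theorem~\ref{thm:main}.

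\section*{AI-disclosure}
An AI system developed the arguments and wrote this manuscript. The proofs
have not been independently refereed.

\end{document}
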